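\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\Bb{\mathbf B}
\def\lam{\lambda}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\w{\omega}
\def\vt{\vartheta}
\def\la{\langle}
\def\ra{\rangle}
\def\Dg{\mathcal D}
\def\Eg{\mathcal E}
\def\Ng{\mathcal N}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Wave operators outside convex polytopes]
{The $L^p$-boundedness of wave operators outside convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wave operators for the Dirichlet Laplacian outside a convex polytope in $\R^n$, $n\geq 3$, are isomorphisms of $L^p$ spaces for all $1<p<\infty$. Hence every $L^p$-$L^q$ estimate, $1<p,q<\infty$, for a function of the free Laplacian holds outside the polytope. This includes the global dispersive estimates without loss. If the boundary of a convex obstacle contains a smooth curved piece, the wave operators are unbounded in $L^p$ for every $p\neq 2$.
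\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\Theta\subset\R^n$, $n\geq3$, be a compact convex set with interior points and $\Omega=\R^n\setminus\Theta$. Let $H=-\Delta$ be the Dirichlet Laplacian on $\Omega$ and $H_0=-\Delta$ the Laplacian on $\R^n$. We extend functions on a domain by zero and write $1_\Omega$ for the restriction to $\Omega$. The wave operators are the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}1_\Omega e^{-itH_0}.
\]
They are unitary from $L^2(\R^n)$ to $L^2(\Omega)$ (\cite{Wi}) and, for Borel functions $f$,
\begin{equation}\label{inter}
f(H)=W_\pm f(H_0)W_\pm^* .
\end{equation}
Thus $L^p$ bounds for $W_\pm$ carry all estimates for $f(H_0)$ over to $f(H)$ at once.

We recall some known results. For $-\Delta+V$ with decaying $V$, such bounds go back to Yajima \cite{Y1}; see \cite{BS} for structure formulas, \cite{Y2} for threshold singularities in the plane and \cite{ChMY} for $p=1,\infty$. For dilation invariant perturbations, the wave operators are Mellin multipliers (\cite{Ri}). This has given $L^p$ bounds for inverse square and critical electromagnetic potentials (\cite{MSZ,DGZ}). In all these problems waves of high frequency travel essentially along straight lines.

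An obstacle reflects waves of high frequency, and we know of no earlier $L^p$ bound, $p\ne2$, for the wave operators of a bounded obstacle in $\R^n$, $n\geq 3$. Estimates for $f(H)$ have been proved one at a time. Strichartz estimates hold outside smooth strictly convex obstacles (\cite{I}). Outside a ball, the free dispersive estimate holds if $n=3$ and fails if $n\geq4$ (\cite{IL}). In the plane, resolvent and Strichartz estimates are known outside non-trapping polygons without three collinear vertices (\cite{BW,BMW}), and sharp Bochner--Riesz estimates are known on wedges (\cite{JZZ}). For corners in higher dimensions, the diffraction of singularities is studied in \cite{MVW}.

Our main result is the following theorem.

\begin{theorem}\label{main}
Let $n\geq3$ and let $\Theta$ be a convex polytope with interior points. Then, for all $1<p<\infty$, $W_\pm$ extend to isomorphisms from $L^p(\R^n)$ onto $L^p(\Omega)$ with inverses $W_\pm^*$.
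\end{theorem}

There is no condition on the angles of $\Theta$. By \eqref{inter} we obtain:

\begin{corollary}
For $1<p,q<\infty$ there is a constant $C$, independent of $f$, such that
\[
C^{-1}\|f(H_0)\|_{\Bb(L^p,L^q)}\leq\|f(H)\|_{\Bb(L^p,L^q)}\leq C\|f(H_0)\|_{\Bb(L^p,L^q)}.
\]
In particular, $\|e^{-itH}v\|_p\leq C|t|^{-n(\frac12-\frac1p)}\|v\|_{p'}$ for $2\leq p<\infty$ and $t\neq0$.
\end{corollary}

The faces have to be flat:

\begin{proposition}\label{neg}
Let $\Theta$ be convex. If $\partial\Theta$ is smooth near a point where its second fundamental form is not zero, then $W_\pm$ are unbounded in $L^p$ for every $p\neq2$.
\end{proposition}

For polytopes we do not decide the cases $p=1,\infty$. Nor do we treat the Neumann condition or non-convex polyhedra.

We now describe the method and fix notation. Following \cite{Y2}, we call an operator \emph{good} if it is bounded in $L^p$ for all $1<p<\infty$. By duality and complex conjugation it suffices to prove that $W_-$ is good. Let $G_0(\lam)=(H_0-(\lam+i0)^2)^{-1}$. Let $u(x,\xi)$ be the solution of $(\Delta+|\xi|^2)u=0$ in $\Omega$ which vanishes on $\partial\Omega$ and for which $u-e^{ix\xi}$ is outgoing. The stationary formula (\cite{Wi}) is
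\begin{equation}\label{sta}
W_-f(x)=(2\pi)^{-n/2}\int u(x,\xi)\hat f(\xi)\,d\xi,\qquad \hat f\in C_0^\infty(\R^n\setminus\{0\}).
\end{equation}
We assume $0\in\Theta\subset B_{R-1}=\{|x|<R-1\}$. We take a smooth $\ph_\infty$ which is $0$ on $B_R$ and $1$ outside $B_{R+1}$. Then
\begin{equation}\label{far}
\ph_\infty u(\cdot,\xi)=e^{ix\xi}+G_0(|\xi|)[H,\ph_\infty]u(\cdot,\xi).
\end{equation}
We fix $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$ and set $\chi_{\leq\Lambda}(\lam)=\chi(\lam/\Lambda)$ and $\chi_{>\Lambda}=1-\chi_{\leq\Lambda}$.

The guiding idea is taken from Yajima \cite{Y2}, who builds on \cite{CMY}. There, each term of the multiple scattering expansion is written by means of translates of one dilation invariant singular integral, the operator $K$ with kernel $c(|x|^2-|y|^2\pm i0)^{-1}$, $x,y\in\R^2$. All factors which depend on the energy, including the propagation from one scatterer to the next, are moved through the spectral measure and become good operators commuting with $H_0$. We use $K$ in this way for the last term of \eqref{far}. Near $\partial\Theta$ we replace $K$ by the wave operators of the tangent cones. The propagation between scatterers then becomes a matrix $A(\lam)$ of good operators which intertwine the Laplacians of different cones.

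Section 2 contains the estimate for $K$ and basic facts on cones. In section 3 we prove by induction on the dimension that the wave operators of the cones are good, and we estimate the operators from which $A(\lam)$ is built. Unlike the factors in \cite{Y2}, $A(\lam)$ does not decay as $\lam\to\infty$, and diffracted rays can run around $\Theta$ forever. In section 4 we show, by a second induction, that such rays carry no mass in the high frequency limit. Hence a power of $A(\lam)$ tends to zero in $L^2$, and interpolation makes the Neumann series converge in $L^p$. This gives the high energy estimate in section 5. Section 6 treats low energies, and section 7 proves Proposition \ref{neg}.

\section{Preparatory estimates}

\subsection{Superpositions of $K$}
We need to allow one more derivative than in \cite{Y1,Y2}, since $[H,\ph_\infty]$ is of first order.

\begin{lemma}\label{K}
Let $f(z,\xi)$ be smooth for $\xi\neq0$, vanish for $z$ outside a compact set and satisfy $|\partial_z^\alpha\partial_\xi^\beta f|\leq C_{\alpha\beta}\la\xi\ra|\xi|^{-|\beta|}$. Then the following operator is good:
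\[
v\mapsto\int G_0(|\xi|)\big[f(z,\xi)e^{iz\xi}\big]\hat v(\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
For $f=a(z)$ the operator is a multiple of $\Gamma_a=\int_0^\infty e^{-itH_0}ae^{itH_0}dt$. We expand $f$ in a Fourier series in $z$ and apply Mikhlin's theorem to the coefficients. It then suffices to show that $\Gamma_a$ and $\Gamma_a\nabla$ are good, with norms at most $C\|a\|_{C^N}$ for $a$ supported in a fixed ball. They are bounded in $L^2$ by the smoothing estimate $\|a_1e^{itH_0}v\|_{L^2(\R,H^{1/2})}\leq C\|v\|_2$, $a_1\in C_0^\infty$ (\cite{KY}).

The kernel of $\Gamma_a$ is $k(w,s)$, where $w=x-y$, $s=|x|^2-|y|^2$ and
\[
k(w,s)=c\int_0^\infty\sigma^{n-2}e^{i\sigma s}\hat a(2\sigma w)\,d\sigma
=c'\int\frac{a(z)\,dz}{(|x-z|^2-|y-z|^2+i0)^{n-1}} .
\]
It is homogeneous of degree $1-n$ in $(w,s)$. It is smooth for $w\ne0$ by the first formula and for $|w|\ll|s|$ by the second. Consider the metric $\rho(x,y)=|w|+|s|$. The volume $V(x,\rho)$ of its balls is comparable to
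\[
\rho^n\la x\ra^{-1},\qquad \rho\la x\ra^{n-2},\qquad \rho^{n/2}
\]
for $\rho\leq\la x\ra$, $\la x\ra\leq\rho\leq\la x\ra^2$ and $\rho\geq\la x\ra^2$ respectively. So Lebesgue measure is doubling. Since $\la y\ra\leq C(\la x\ra+\rho^{1/2})$, we also have
\[
\rho^{1-n}+\la y\ra\rho^{-n}\leq C/V(x,\rho),\qquad\rho=\rho(x,y).
\]
Hence $k$ and the kernel $\nabla_wk+2y\partial_sk$ of $\Gamma_a\nabla$ are bounded by $C/V(x,\rho)$. They change by at most $C\rho'/(\rho V(x,\rho))$ if $x$ or $y$ is moved by a distance $\rho'\leq\rho/10$. The Calder\'on--Zygmund theorem on spaces of homogeneous type (\cite{CW}) finishes the proof.
\end{proof}

\subsection{Models}
A \emph{model} in $\R^m$ is either $\R^m$ or the non-empty complement $M$ of a closed convex polyhedral cone with interior points. The points which can serve as its vertex form an affine subspace, the \emph{axis} of $M$. If the axis is not a point, then $M\cong\R\times M'$ with a model $M'$ in $\R^{m-1}$. We write $H_M$ for the Dirichlet Laplacian and $G_M(\lam)$ for its outgoing resolvent.

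Near a point $x$ of its closure, a model or the exterior of a convex polytope coincides with a model $M_x$ with vertex $x$, the \emph{tangent model}. We denote by $\pi_x$ the orthogonal projection onto the axis of $M_x$.

Let $m\geq2$, let $0$ be a vertex of $M$ and write $x=r\w$. On the link $Y=M\cap\Sp^{m-1}$, with the Dirichlet condition, define
\[
\nu=(-\Delta_Y+(m-2)^2/4)^{1/2}.
\]
We use the same letter for its eigenvalues. Objects belonging to $M'$, $M_j$ and $\R^m$ are written $\nu'$, $\nu_j$, $\nu_0$ and so on. Set
\[
E_M(\lam)g(r\w)=\lam^{\frac12}r^{1-\frac m2}\big(J_\nu(\lam r)e^{\frac{i\pi}2(\nu+1-\frac m2)}g\big)(\w),\qquad g\in L^2(Y).
\]
By Hankel's inversion formula, $f=\int_0^\infty E_M(\lam)\tilde f(\lam)d\lam$ defines a unitary map $f\mapsto\tilde f$ from $L^2(M)$ to $L^2(\R_+,L^2(Y))$ which turns $H_M$ into $\lam^2$. We put $F_Mf(\lam\w)=\lam^{(1-m)/2}\tilde f(\lam)(\w)$. For $M=\R^m$ this is the Fourier transform. Since $\int_0^XJ_\nu(x)^2x\,dx\leq CX$ uniformly in $\nu$, the operators $E_M(\lam)$ and $\lam^{-1}\nabla E_M(\lam)$ are bounded into $L^2$ of bounded sets, uniformly for $\lam\geq1$.

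A family $T(\lam)\colon L^2(Y')\to L^2(Y)$ defines an operator $W(T)$ from $L^2(M')$ to $L^2(M)$ by $\widetilde{W(T)f}=T\tilde f$. We call $T$ a \emph{good family} if $W(T)$ is good. Products and adjoints of good families are good.

Weber's exponential integral (\cite[\S13.31]{Wa}) gives
\begin{equation}\label{weber}
e^{-itH_M}f(x)=(2it)^{-\frac m2}e^{i|x|^2/4t}F_M(e^{i|\cdot|^2/4t}f)(x/2t),\quad t>0.
\end{equation}
It follows that
\begin{equation}\label{WM}
W_M:=\lim_{t\to\infty}e^{itH_M}1_Me^{-itH_0}=F_M^{-1}1_MF_0,\qquad W_MW_M^*=1 .
\end{equation}
For multiplication by $a\in C^\infty(\Sp^{m-1})$, acting from $L^2(Y')$ to $L^2(Y)$, we therefore have
\begin{equation}\label{Wa}
W(a)=W_M\,a(D/|D|)\,W_{M'}^* .
\end{equation}
If $e$ is parallel to the axis, \eqref{weber} also gives $\partial_eE_M(\lam)=i\lam E_M(\lam)(e\cdot\w)$. A change of vertex thus only multiplies $\tilde f$ by a factor $e^{i\lam e\cdot\w}$, and we identify the resulting representations.

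Dirichlet heat kernels are dominated by those of $\R^m$ and $\Sp^{m-1}$. Hence $\nu$ has $O(k^{m-1})$ eigenvalues below $k$, and its normalized eigenfunctions are $O(\la\nu\ra^{(m-1)/2})$. For the same reason Mikhlin's theorem holds for $P=\nu$ and $P=H_M^{1/2}$ (\cite{DOS}): for $1<p<\infty$,
\[
\|f(P)\|_{\Bb(L^p)}\leq C\max_{j\leq N}\sup|s^jf^{(j)}(s)|.
\]

\begin{lemma}\label{mult}
Let $(P_1,P_2)$ be $(D_t,\nu)$ on $\R_t\times Y$ or $(H_M^{1/2},\nu)$ on $M$. If all $s_1^js_2^k\partial_1^j\partial_2^kf$ are bounded, then $f(P_1,P_2)$ is good. Its norm is controlled by finitely many of these bounds.
\end{lemma}

\begin{proof}
This is the usual proof of Marcinkiewicz's theorem. The eigenvalue $\nu=0$, which occurs only for $M=\R^2$, is split off. For $\beta_1,\beta_2\in C_0^\infty(\R\setminus\{0\})$, Mikhlin's theorem and Khintchine's inequality bound
\[
\Big(\sum_{j,k}|\beta_1(2^{-j}P_1)\beta_2(2^{-k}P_2)v|^2\Big)^{1/2}
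\]
in $L^p$ by $C\|\beta_1\|_{C^N}\|\beta_2\|_{C^N}\|v\|_p$. Expand each dyadic piece of $f$ in a Fourier series and use this bound in $L^p$ and $L^{p'}$.
\end{proof}

\subsection{Operators between links}
Let $B\colon L^2(Y')\to L^2(Y)$ be bounded. We write
\[
B(s)=e^{is\nu}Be^{-is\nu'},\qquad\gamma=\nu-\nu',\qquad\Pi_k=1_{[k,k+1)}(\nu).
\]
We denote by $\phi[B]$ the operator obtained by multiplying the matrix entries of $B$, in bases of eigenfunctions, by $\phi(\nu,\nu')$. Thus $B(s)=e^{is\gamma}[B]$.

\begin{definition}
(1) $B$ is \emph{almost diagonal} if $\|\Pi_kB\Pi'_l\|\leq C_N\la k-l\ra^{-N}$ for all $N$. It is \emph{smoothing} if this holds with $k+l$ in place of $k-l$.

(2) $B$ is \emph{regular} if it is almost diagonal and $B(s)$ is bounded in $L^p$, locally uniformly in $s\in\R$, for all $1<p<\infty$.

(3) A smooth function $a$ is \emph{adapted} to two domains if, near each point $x\in\supp a$ in the closure of either, the domains coincide and $a(x')$ is a smooth function of $\pi_xx'$ and $|x'-\pi_xx'|^2$. A function on $\Sp^{m-1}$ is adapted if its extension of degree $0$ is so on $\R^m\setminus\{0\}$. It is then a smooth function of $\pi_\w\w'$ near each such $\w$.
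\end{definition}

Adapted functions form an algebra. It contains the radial bump functions of small balls, or caps, centered at points of the closure. Hence there are arbitrarily fine adapted partitions of unity, of the form $\theta_j\prod_{i<j}(1-\theta_i)$.

If $B$ is almost diagonal, $B(s)$ is smooth in the norm of $\Bb(L^2)$. Moreover,
\begin{equation}\label{crude}
|\phi|\leq C\la\gamma\ra^N\la\nu'\ra^{-3m}\ \Longrightarrow\ \phi[B]\ \text{is regular},
\end{equation}
because the eigenfunction expansion of the kernel then converges absolutely and uniformly, even after multiplication by any power of $\gamma$. If $B$ is regular and $w\in C_0^\infty(\R)$, then
\begin{equation}\label{Balpha}
B_\alpha=\frac1{2\pi}\int w(s)e^{-i\alpha s}B(s)\,ds\quad\text{satisfies}\quad\|B_\alpha\|_{\Bb(L^p)}\leq C_{p,N}\la\alpha\ra^{-N}.
\end{equation}
This follows by interpolating the decay in $L^2$ with the bounds in $L^q$. In particular, $B(s)$ is then smooth in $\Bb(L^p)$.

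\begin{lemma}\label{ladder}
{\rm (1)} If $e$ is parallel to the axis of $M$, then $e^{i\pi\nu}(e\cdot\w)=-(e\cdot\w)e^{i\pi\nu}$.

{\rm (2)} An adapted function $a\colon L^2(Y')\to L^2(Y)$ is almost diagonal.
\end{lemma}

\begin{proof}
Let $g$ be an eigenfunction with eigenvalue $\nu>0$ and $v=r^{\nu+1-m/2}g$. Then $v$, $\partial_ev$ and $(e\cdot x)v-|x|^2\partial_ev/2\nu$ are homogeneous and harmonic. They are locally in $H^1$ and vanish on $\partial M$; for $\partial_ev$ this follows by taking difference quotients. Hence $e\cdot\w$ changes $\nu$ by exactly $\pm1$. This is clear also for $\nu=0$, and (1) follows.

A polynomial of degree $d$ in the coordinates of the axis changes $\nu$ by at most $d$. By polynomial approximation, smooth functions of these coordinates are almost diagonal.

Now let $a$ be a function of $\pi_\w\w'$ supported in an open cap about $\w$ in which $Y$, $Y'$ and the link of $M_\w$ coincide. Take an even Schwartz function $f\geq0$ with $f\geq1$ on $[0,1]$ and $\hat f$ supported near $0$. Put $f_k(s)=f(s-k)+f(s+k)$. By the finite propagation speed of $\cos t\nu$, the operator $f_k(\nu)af_l(\nu')$ is the same as on the link of $M_\w$. So $a$ is almost diagonal. A general $a$ equals $\sum_j(a\theta_j)\prod_{i<j}(1-\theta_i)$, where all $a\theta_j$ and $\theta_i$ are of this special form.
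\end{proof}

\section{Estimates on cones}

\subsection{Wave operators of models}

\begin{theorem}\label{cone}
For every model $M$, $W_M$ is good. If $m\geq2$, then $e^{\pm i\pi\nu}$ are good and adapted functions between links are regular.
\end{theorem}

We first compare goodness and regularity by the Mellin transform, which is used in the same way in \cite{Ri,MSZ,DGZ}. Let
\[
\mu(z,\nu)=e^{i\pi\nu/2}\,\Gamma\Big(\frac{\nu+1-z}2\Big)\Big/\Gamma\Big(\frac{\nu+1+z}2\Big),\qquad\sigma=\frac{\mu(z,\nu)}{\mu(z,\nu')} .
\]
Let $B$ be independent of $\lam$. The formula for $\int_0^\infty J_\nu(t)t^zdt$ (\cite[\S13.24]{Wa}) shows that $W(B)$ is the Mellin multiplier
\[
r^{z-m/2}g\mapsto r^{z-m/2}\sigma[B]g,\qquad z\in i\R .
\]
Each entry of $\sigma[B]$ is holomorphic for $|\Re z|<m/2$ and bounded on closed substrips. Hence $W(B)$ is bounded in $L^p$ if and only if $\sigma[B]$, with $z=\frac m2-\frac mp+i\tau$, is a Fourier multiplier in $\tau$ from $L^p(\R\times Y')$ to $L^p(\R\times Y)$.

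Fix $p$ and write $(\tau,\nu')=\varrho(\cos\vt,\sin\vt)$ with $0\leq\vt\leq\pi$. For $\varrho\geq1$ and any $L$,
\begin{equation}\label{exp}
\sigma=e^{i\vt\gamma}\sum_{j<L}\varrho^{-j}q_j(\vt,\gamma)+O(\la\gamma\ra^{N_L}\varrho^{-L}).
\end{equation}
Here $q_0=1$, and the $q_j$ are polynomials in $\gamma$ with coefficients in $C^\infty[0,\pi]$. The $\tau$-derivative of the remainder obeys the same bound. Indeed, Stirling's formula gives $\partial_\nu\log\mu(z,\nu')\sim i\vt+\sum_{j\geq1}c_j(\vt)\varrho^{-j}$, and \eqref{exp} follows for $|\gamma|\leq\varrho^{1/3}$ by Taylor's formula. For larger $|\gamma|$ it is trivial, since $\sigma$ and $\partial_\tau\sigma$ are bounded by a power of $\la\gamma\ra$.

\begin{lemma}\label{RG}
If $B$ is regular, then $W(B)$ is good.
\end{lemma}

\begin{proof}
Take $w=1$ near $[0,\pi]$ in \eqref{Balpha}. By Fourier inversion, the $j$-th term of \eqref{exp}, cut off to $\varrho\geq1$, contributes
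\[
\int B_\alpha\,\big\{e^{i\vt\alpha}q_j(\vt,\alpha)\varrho^{-j}\chi_{>2}(\varrho)\big\}\,d\alpha .
\]
By Lemma \ref{mult}, the function of $(\tau,\nu')$ in braces is a multiplier with norm $O(\la\alpha\ra^N)$. So the integral converges in norm. What remains of $\sigma$ has an inverse Fourier transform in $\tau$ with $L^1$ norm $O(\la\gamma\ra^{N_L}\la\nu'\ra^{1-L})$. For $L=3m+1$ it is summed as in \eqref{crude}.
\end{proof}

\begin{lemma}\label{GR}
Suppose $W_M$ and $W_{M'}$ are good. Then $e^{\pm i\pi\nu}$ are good and every adapted $a\colon L^2(Y')\to L^2(Y)$ is regular.
\end{lemma}

\begin{proof}
By \eqref{WM}, the complex conjugate of $W_M$ is $\overline{W}_M=e^{-i\pi\nu}W_Me^{i\pi\nu_0}$. The operator $e^{i\pi\nu_0}$ is a multiple of the reflection $x\mapsto-x$. Hence $e^{i\pi\nu}=W_Me^{i\pi\nu_0}\overline W_M^{\,*}$ is good, and it remains to bound $a(s)$ for $0\leq s\leq\pi$.

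For $w\in C_0^\infty(0,\pi)$ put $a_w=\int w(s)a(s)ds$. We claim that for every $1<q<\infty$ there is an $N$ such that
\begin{equation}\label{avg}
\|a_w\|_{\Bb(L^q)}\leq C\|w\|_{C^N}.
\end{equation}
Let $\sigma_\tau$ be $\sigma$ on the line which belongs to $q$. By \eqref{Wa}, $\sigma_\tau[a]$ is a multiplier on $L^q$, and hence on $L^q(\ell^2)$. We test it on $(e^{i\tau_jt}\chi(\ep t)g_j)_j$ and let $\ep\to0$, as in \cite{CP}. For arbitrary $\tau_j$ this gives
\begin{equation}\label{Rb}
\|(\sigma_{\tau_j}[a]g_j)_j\|_{L^q(\ell^2)}\leq C\|(g_j)_j\|_{L^q(\ell^2)} .
\end{equation}
Let $\beta=\chi_{\leq2}-\chi_{\leq1}$ on $\R_+$ and $k(c)=w(\operatorname{arccot}c)/(1+c^2)$. Define
\[
S_w=\sum_{j\geq1}\int_\R\sigma_{2^jc}[a]\,k_c(2^{-j}\nu')\,dc,\qquad k_c(s)=k(c/s)\beta(s)/s .
\]
Take $\tilde\beta\in C_0^\infty(\R_+)$ equal to $1$ near $\supp\beta$. By \eqref{crude} we may insert $\tilde\beta(2^{-j}\nu)$ on the left of the $j$-th term. Then \eqref{Rb} and the Littlewood--Paley inequalities give
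\[
\|S_w\|_{\Bb(L^q)}\leq C\int\|k_c\|_{C^N}dc\leq C\|w\|_{C^N}.
\]
On the other hand, the substitution $2^jc=\nu'\cot\vt$ shows that
\[
S_w=\phi[a],\qquad\phi=\chi_{>2}(\nu')\int w(\vt)\sigma_{\nu'\cot\vt}\,d\vt .
\]
We insert \eqref{exp} with $\varrho=\nu'/\sin\vt$, and remove the powers of $\gamma$ by integrating by parts in $\vt$. Up to a term covered by \eqref{crude},
\[
S_w=\sum_{j<3m}a_{L_jw}\,\nu'^{-j}\chi_{>2}(\nu'),
\]
where $L_0=1$ and the $L_j$ are differential operators with coefficients in $C^\infty[0,\pi]$. Multiply this by $\nu'^{-l}$. Downward induction from $l=3m$, where \eqref{crude} applies, bounds $a_w\nu'^{-l}\chi_{>2}(\nu')$ by some $C^N$ norm of $w$. For $l=0$ we obtain \eqref{avg}.

Let $0\leq s\leq\pi/2$. Take $w\in C_0^\infty(1,\frac32)$ with integral $1$ and with vanishing moments of orders $1,\dots,N'$. Put $w_j(t)=2^jw(2^j(t-s))$, $j\geq0$. Since $a(\cdot)$ is smooth in $\Bb(L^2)$,
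\[
\|a_{w_j}-a(s)\|_{\Bb(L^2)}\leq C2^{-jN'},\qquad\|a_{w_j}\|_{\Bb(L^q)}\leq C2^{j(N+1)} .
\]
Here $N$ does not depend on $N'$. If $p$ lies strictly between $2$ and $q$ and $N'$ is large, then $\sum(a_{w_{j+1}}-a_{w_j})$ converges in $\Bb(L^p)$, uniformly in $s$. For $\pi/2\leq s\leq\pi$ we use $w(-t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
For $M=(0,\infty)$, $W_Mf(x)=f_+(x)-f_+(-x)$, where $f_+$ is the positive frequency part of $f$. So $W_M$ is good. Let $m\geq2$ and assume the result in dimension $m-1$. Since $W_{\R\times M'}=1\otimes W_{M'}$, we need only consider $M$ whose axis is $\{0\}$.

Cover $\overline Y$ by small caps in which $Y$ coincides with the links $Y_j$ of tangent models $M_j$. The axes of the $M_j$ contain lines, so the $W_{M_j}$ are good. Take adapted $\psi_j,\ph_j$ supported in these caps, with $\sum\psi_j=1$ on $\overline Y$ and $\ph_j=1$ in the $3\delta$-neighborhood of $\supp\psi_j$.

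For $|t|\leq\delta$ we can write $e^{it\nu}=f_1(\nu)+f_2(\nu)$, where $f_1$ is even, $\supp\hat f_1\subset[-2\delta,2\delta]$ and $f_2$ decreases rapidly. By finite propagation speed,
\[
e^{it\nu}\equiv\sum_j\ph_je^{it\nu_j}\psi_j
\]
modulo smoothing operators. Products of smoothing and almost diagonal operators are smoothing, and smoothing operators are good.

Consider $\psi_{j_0}\colon L^2(Y_{j_0})\to L^2(Y)$. Using the last formula $N$ times, we obtain
\[
\psi_{j_0}(Nt)\equiv\sum_{j_1,\dots,j_N}\ph_{j_N}B_N(t)B_{N-1}(2t)\cdots B_1(Nt).
\]
Here $B_1=\psi_{j_1}\psi_{j_0}$ and $B_k=\psi_{j_k}\ph_{j_{k-1}}$ for $k\geq2$, and $B_k$ acts from $L^2(Y_{j_{k-1}})$ to $L^2(Y_{j_k})$. The $B_k$ are regular by Lemma \ref{GR}. Hence $\psi_{j_0}$ is regular, and $W_M=\sum_jW(\psi_j)W_{M_j}$ is good by Lemma \ref{RG}. The other statements follow from Lemma \ref{GR}.
\end{proof}

All these estimates are linear in $B$ or $a$. Each uses only finitely many of the bounds in the definition of regularity, or finitely many derivatives of the functions which represent $a$ in fixed caps.

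\subsection{Transfer between two models}
From here to the end of this section $m=n$, so that $\nu\geq1/2$.

\begin{proposition}\label{shell}
Let $M$ and $M'$ have the common vertex $0$ and let $a\in C_0^\infty(\R^n\setminus\{0\})$ be adapted to them. Then the following families are good:
\[
E_M^*\,a\,E_{M'},\qquad\chi_{>1}(\lam)\lam^{-1}E_M^*\,a\,(x\cdot\nabla)E_{M'} .
\]
\end{proposition}

\begin{proof}
After a partition of unity in $r$, the functions $a(r\,\cdot)$ on $\Sp^{n-1}$ are adapted with the same caps. Write
\[
ra(r\w)=\frac1{2\pi i}\int_{\Re z=1/2}a_z(\w)r^{-z}dz .
\]
Then $a_z$ is entire in $z$. By Theorem \ref{cone} it is regular, with bounds which decrease rapidly in $\Im z$.

The Weber--Schafheitlin formula (\cite[\S13.41]{Wa}) reads
\[
I_{\nu,\nu'}(z):=\int_0^\infty J_\nu(r)J_{\nu'}(r)r^{-z}dr
=c(z,\gamma)\,\frac{\Gamma(\frac{2\nu'+\gamma+1-z}2)}{\Gamma(\frac{2\nu'+\gamma+1+z}2)},
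\]
where $c(z,\gamma)=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}(\cos s)^{z-1}e^{i\gamma s}ds$. Hence
\begin{equation}\label{mel}
E_M^*aE_{M'}=\frac1{2\pi i}\int_{\Re z=1/2}B^z\Big(\frac\lam{\nu'}\Big)^z\frac{dz}z,\qquad
B^z=\big(ze^{-i\pi\gamma/2}I_{\nu,\nu'}(z)\nu'^z\big)[a_z].
\end{equation}

Let $|\Re z|\leq1/2$. Then $zc(z,\cdot)$ is the Fourier transform of a distribution of order at most $2$ supported in $[-\pi/2,\pi/2]$. This distribution is holomorphic and polynomially bounded in $z$. By Stirling's formula, $\nu'^z$ times the quotient of Gamma functions is a polynomial in $z,\gamma,1/\nu'$, up to $O(\la z\ra^N\la\gamma\ra^N\nu'^{-3n})$. By \eqref{crude} and \eqref{Balpha}, $B^z$ is regular. So $W(B^z)$ is good and holomorphic, with rapidly decreasing norms.

In \eqref{mel} write $B^z=(B^z-e^{z^2}B^0)+e^{z^2}B^0$. For the first part we move the contour to $\Re z=0$. There $(\lam/\nu')^z$ is good with polynomial bounds, by Lemma \ref{mult}. The second part gives $B^0\Phi(\log(\lam/\nu'))$, where $\Phi'$ is a Gaussian. This too is good by Lemma \ref{mult}.

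For the second family we use $J'_{\nu'}(r)=\nu'J_{\nu'}(r)/r-J_{\nu'+1}(r)$. This replaces $I_{\nu,\nu'}(z)$ by $\nu'I_{\nu,\nu'}(z+1)-I_{\nu,\nu'+1}(z)$, and the same argument applies to each of the two terms.
\end{proof}

\subsection{Factorization of the resolvent}
We call a family of operators \emph{negligible} if it is $O(\lam^{-\infty})$ as $\lam\to\infty$, together with all its $\lam$-derivatives.

Let $M$ have vertex $0$ and let $\ph$ be smooth, with $\supp\nabla\ph\subset\{\rho\leq r\leq\rho'\}$. Take an adapted partition of unity $\{b_l\}$ on $\overline Y$. We assume that $b_l$ is supported in an open cap of radius less than $1/4$ about $e_l\in\overline Y$, in which $Y$ coincides with the link of $M_l=M_{e_l}$.

\begin{proposition}\label{fact}
There are $0<\delta<\rho/16$ and good families $T_l$ such that, for $\psi\in C_0^\infty(B_\delta)$,
\[
\psi G_M(\lam)[H,\ph]=\psi E_MQ+N,\qquad Q=\frac{i\pi}\lam\sum_lT_lE_{M_l}^*b_l[H,\ph],
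\]
where $N$ is negligible from $L^2$ to $L^\infty$. If $M=\R^n$, it is negligible from $L^2$ to every $C^k$.
\end{proposition}

\begin{proof}
Choose functions $\tilde b_l$ of $e_l\cdot\w$, supported in the same caps and equal to $1$ in the $2\ep$-neighborhood of $\supp b_l$. Let $\delta=\ep\rho/16$. Let $\kappa=\kappa(\nu/\lam)$ be a smooth cutoff which is $1$ for $\nu\leq2\delta\lam$ and $0$ for $\nu\geq3\delta\lam$.

For $r<r'$ the kernel of $G_M$ is
\[
\tfrac{i\pi}2(rr')^{1-\frac n2}J_\nu(\lam r)H^{(1)}_\nu(\lam r').
\]
For bounded $\Im z$ we have $|J_\nu(z)|\leq C|ez/2\nu|^\nu$ and, if $\Re z\geq1$, $|H_\nu^{(1)}(z)|\leq C+C(2\nu/\Re z)^\nu$. So the modes with $\nu\geq2\delta\lam$ are exponentially small in $\nu$ for $r\leq\delta$ and $\rho\leq r'\leq\rho'$. By Cauchy's estimates, so are their derivatives. We may thus insert $\kappa$.

Let $\zeta\in C_0^\infty(-\ep,\ep)$ be even and equal to $1$ on $[-\ep/2,\ep/2]$, and put
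\[
k(x,\nu)=\frac1\pi\int\zeta(s)e^{ix\cos s}\cos(\nu s)\,ds .
\]
For $0\leq\nu\leq\ep x/4$, the phase in Schl\"afli's integral for $H^{(1)}_\nu$ (\cite[\S6.21]{Wa}) is stationary only at $s=\arcsin(\nu/x)$. Integration by parts gives, modulo $O(x^{-\infty})$ with all derivatives,
\begin{equation}\label{HJ}
e^{i\pi\nu/2}H_\nu^{(1)}(x)\equiv k(x,\nu),\qquad2e^{i\pi\nu/2}J_\nu(x)\equiv k(x,\nu)+\bar k(x,\nu)e^{i\pi\nu}.
\end{equation}
By finite propagation speed,
\[
b_lk(x,\nu)=b_lk(x,\nu_l)\tilde b_l,\qquad b_l\bar k(x,\nu_l)e^{i\pi\nu_l}\tilde b_l=0 .
\]
For the second identity we used Lemma \ref{ladder} (1): the range of $e^{i\pi\nu_l}\tilde b_l$ is supported near $-e_l$.

Since $\tilde b_l$ is almost diagonal, the part of $\tilde b_l\kappa$ with $\nu_l>4\delta\lam$ is negligible. Therefore \eqref{HJ} yields
\[
b_le^{i\pi\nu/2}H^{(1)}_\nu(\lam r')\kappa\equiv2b_le^{i\pi\nu_l/2}J_{\nu_l}(\lam r')\tilde b_l\kappa ,
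\]
with an error which is negligible into $H^1$ of $\{\rho\leq r'\leq\rho'\}$. Transposing, we obtain the formula of the proposition with
\[
T_l=e^{-i\pi\nu}\kappa\,\tilde b_l\,e^{i\pi\nu_l}.
\]
This is good by Theorem \ref{cone}, \eqref{Wa} and Lemma \ref{mult}. Finally, $\psi E_M$ and its $\lam$-derivatives are polynomially bounded into $L^\infty$, and into $C^k$ if $M=\R^n$.
\end{proof}

\section{Propagation estimate}

Let $U(t)=e^{-ithH/2}$ for $h>0$. In this section we prove:

\begin{proposition}\label{escape}
Let $\Theta\subset B_{R_1}$ be a convex polytope containing $0$. Let $a_i\in C_0^\infty(B_{R_1})$, $f\in C_0^\infty(\frac14,4)$ and $t_i\geq0$ with $\sum t_i\geq22R_1$. Then
\[
\lim_{h\to0}\|a_LU(t_L)\cdots a_1U(t_1)a_0f(h^2H)\|_{\Bb(L^2)}=0 .
\]
\end{proposition}

For the induction we allow $\Omega=\R^m\setminus\Theta$ to be either a model or the exterior of a convex polytope, in any dimension $m\geq1$.

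\subsection{The semiclassical limit}
Fix a sequence $h_k\to0$ and a free ultrafilter. Bounded sequences $(v_k)$ in $L^2(\Omega)$, with the norm $\lim\|v_k\|$ and modulo null sequences, form a Hilbert space. Uniformly bounded sequences of operators act on it.

The operators $a(x)$ and $f(h^2H)$, $a,f\in C_0^\infty$, commute on this space. On the closed span of the ranges of the products $a(x)f(h^2H)$, they are functions of commuting selfadjoint operators $X=(X_1,\dots,X_m)$ and $\mathsf E$. Let $\Dg$ be the set of vectors in this span whose joint spectral support is compact. By the \emph{support} of a vector we mean its spectral support for $X$. We put
\[
\Ng=\{v\in\Dg\colon v\text{ is supported in }\partial\Omega\},\qquad X(t)=U(-t)XU(t).
\]

We use two standard facts.

(a) If $\mathsf E\leq c^2$ on $v\in\Dg$, then $U(t)v$ is supported within distance $c|t|$ of the support of $v$, and it depends only on $\Omega$ near this set. To see this, express $U(t)f(h^2H)$ by $\cos(sH^{1/2})$ and use finite propagation speed. In particular, $X(t)v$ is continuous in $t$. Also, the representatives $f(h^2H)a(x)v_k$ of $v$ decrease rapidly outside a ball, so that their moments converge to those of $v$.

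(b) The vector $1_\Omega(X)v$ has a semiclassical measure on $T^*\Omega$. By Egorov's theorem (\cite{Z}), $U(t)$ acts as the free group on the part of $v$ carried by the rays $x+s\xi$ which stay in $\Omega$ for $s$ between $0$ and $t$.

We call $v$ \emph{free} if $v=1_\Omega(X)v$ and its measure is carried by rays which avoid $\Theta$ for all $s\geq0$. Then $X(t)v$ is affine in $t\geq0$. A ray which has left a convex set does not return to it. So (b), applied backward in time, gives
\begin{equation}\label{split}
v\in\Ng,\ t\geq0\ \Longrightarrow\ U(t)v=v_1+v_2,\quad v_1\in\Ng,\quad v_2\text{ free}.
\end{equation}

The next lemma is a form of the inequalities of Rellich and Morawetz (\cite{Mo}).

\begin{lemma}\label{rellich}
Let $v\in H_0^1(\Omega)$ and $|x|v\in L^2$.

{\rm (1)} If $\Theta$ is a cone with vertex $0$ and $e\in\Theta$, then $\la e\cdot x\,U(t)v,U(t)v\ra$ is concave in $t$.

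{\rm (2)} If $0\in\Theta$, then $\frac{d^2}{dt^2}\|xU(t)v\|^2\geq2\|h\nabla v\|^2$.
\end{lemma}

\begin{proof}
By density we may assume that all $H^kv$ decrease rapidly, and it suffices to consider $t=0$. The two second derivatives are $h^2\Re\la\partial_ev,Hv\ra$ and $2h^2\Re\la(x\cdot\nabla+\frac m2)v,Hv\ra$.

For $s\geq0$ let $v_s(x)=v(x+se)$ in case (1), and $v_s(x)=e^{-sm/2}v(e^{-s}x)$ in case (2). Then $v_s\in H^1_0(\Omega)$, so that $\Re\la v_s,Hv\ra\leq\|\nabla v_s\|\|\nabla v\|$, with equality at $s=0$. Differentiate at $s=0$.
\end{proof}

\subsection{Waves concentrated on the boundary}
We show that such waves are never deflected.

\begin{lemma}\label{affine}
If $v\in\Ng$, then $X(t)v$ is an affine function of $t\geq0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Localization.} Suppose that $U(t)v$ is supported in a compact set $Z_0$ for $0\leq t\leq T$, and that the lemma holds for $M_x$ for all $x\in Z_0\cap\partial\Omega$. Split $U(t_0)v$ by \eqref{split}, and split $v_1$ further by a fine partition of unity. By (a), each piece evolves as in a tangent model for a time $\delta$ which does not depend on $t_0$. So $X(t)v$ is affine on every $[t_0,t_0+\delta]$, $0\leq t_0\leq T$, and hence on $[0,T]$.

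It is therefore enough to treat models. We do this by induction on $m$.

\emph{Step 2. Products.} Let $\triangle$ be a second difference in $t\geq0$ of $U(-t)xU(t)$, with $x$ cut off outside a large ball. The lemma is asserted for all sequences $h_k$, so by a diagonal argument it is equivalent to
\[
\lim_{\ep\to0}\limsup_{h\to0}\|\triangle f(h^2H)a(x)1_{\{\operatorname{dist}(x,\Theta)<\ep\}}\|=0,\qquad a,f\in C_0^\infty .
\]
This statement on operator norms passes from $M'$ to $\R\times M'$, where the motion in the first variable is free. So we may assume that the axis of $\Omega$ is $\{0\}$ and that the lemma holds for $M_x$ for all $x\neq0$.

\emph{Step 3. The total deflection.} Let $V(\theta)=e^{-i\theta(h^2H+|x|^2)/2h}$. Since $\Omega$ is a cone, the lens transform gives
\begin{equation}\label{lens}
V(\theta)v(x)=(\cos\theta)^{-\frac m2}e^{-i|x|^2\tan\theta/2h}(U(\tan\theta)v)(x/\cos\theta),\quad|\theta|<\tfrac\pi2 .
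\end{equation}
The eigenvalues of $(h^2H+|x|^2)/2h$ are $2l+\nu+1$, $l=0,1,\dots$. So $V(\pi)=-S$ with $S=e^{-i\pi\nu}$. For $m=1$, $Y$ is a point and $\nu=1/2$.

Let $e\in\Theta$ and $z(\theta)=-\la e\cdot x\,V(\theta)v,V(\theta)v\ra$, with $v$ as in Lemma \ref{rellich}. By that lemma and \eqref{lens}, $z''+z\geq0$ on $\R$. Moreover,
\begin{equation}\label{Phi}
\int_0^\pi(z''+z)\sin\theta\,d\theta=z(0)+z(\pi)=\la r\Phi v,v\ra,\quad\Phi=-e\cdot\w-S^*(e\cdot\w)S .
\end{equation}
In particular, $\Phi\geq0$ on $L^2(Y)$. A second difference is an integral of the second derivative against a tent function. So \eqref{lens} and \eqref{Phi} show that every second difference $\triangle_e$ of $-U(-t)(e\cdot x)U(t)$ in $t\geq0$ satisfies
\[
0\leq\triangle_e\leq Cr\Phi ,
\]
with $C$ independent of $h$.

The vectors $e\in\Theta$ span $\R^m$. By the Schwarz inequality for $\triangle_e$, it thus suffices to show that $\la r\Phi v,v\ra=0$ for $v\in\Ng$. This is clear for $m=1$. For $m\geq2$ it follows from
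\begin{equation}\label{claim}
\Phi g_k\to0\quad\text{if }g_k\in L^2(Y)\text{ is bounded and concentrates on }\partial Y.
\end{equation}

\emph{Step 4. Proof of \eqref{claim}.} Suppose first that $1/2\leq h_k\nu\leq2$ on $g_k$, where $h_k\to0$. Take $0\neq\eta\in C_0^\infty(1,2)$. Then $v=(\eta(r)g_k)$ belongs to $\Ng$. For $0<\theta_0<\pi/2$ put
\[
v'=U(-\tan\theta_0)V(\theta_0)v .
\]
By \eqref{lens}, $v'$ is obtained from $v$ by a dilation and a radial quadratic phase. So $v'\in\Ng$ and $h\nu\geq1/2$ on $v'$.

Now $\nu$ commutes with $H$ and with radial cutoffs, and $H\geq r^{-2}(\nu^2-(m-2)^2/4)$. Since $\mathsf E$ is bounded on $v'$, the supports of $U(t)v'$ stay at a positive distance from $0$. By Step 1, $X(t)v'$ is affine for $0\leq t\leq2\tan\theta_0$. By \eqref{lens}, $\lim z(\theta)$ is then a linear combination of $\cos\theta$ and $\sin\theta$ on $[0,2\theta_0]$. The functions $z$ are uniformly Lipschitz, so this remains true on $[0,\pi]$. Hence $\lim(z(0)+z(\pi))=0$, and \eqref{Phi} gives $\Phi g_k\to0$.

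For the general case, let $\beta_j=\beta(2^{-j}\nu)$ be a dyadic partition of unity. Let $b_\ep$ be a smooth cutoff to the $\ep$-neighborhood of $\partial Y$. What we have shown means that
\[
\lim_{\ep\to0}\limsup_{j\to\infty}\|\Phi\beta_jb_\ep\|=0 .
\]
The commutators of the dyadic cutoffs with $\Phi$ and $b_\ep$ are $O_\ep(2^{-j})$. So, up to a compact operator, $\Phi b_\ep$ is the almost orthogonal sum $\sum\tilde\beta_j\Phi\beta_jb_\ep\tilde\beta_j$, where the $\tilde\beta_j$ are slightly wider cutoffs. Its essential norm therefore tends to $0$ with $\ep$. In \eqref{claim} we have $g_k\to0$ weakly and $(1-b_\ep)g_k\to0$. This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{escape}]
Let $\Ng_0$ be the closed subspace of $\Ng$ on which $1/4\leq\mathsf E\leq4$. For $v\in\Ng_0$ and $s,t>0$, Lemma \ref{affine} gives
\[
X(t)v=Xv+(t/s)(X(s)v-Xv).
\]
By (a), the right side is supported within distance $4s$ of $\partial\Omega$. As $s$ is arbitrary, $\Ng_0$ is invariant under $X(t)$. It is then invariant under continuous functions of $X(t)$.

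By Lemma \ref{rellich} (2), $\|X(t)v\|^2\geq(t^2/4-4R_1t)\|v\|^2$ on $\Ng_0$. Since $\Ng_0$ is invariant, this is a lower bound for the spectrum of $|X(t)|^2$ on $\Ng_0$. Therefore
\begin{equation}\label{gone}
a_L(X(t))\Ng_0=\{0\}\quad\text{for }t\geq17R_1 .
\end{equation}

Apply the product in the proposition to a bounded sequence, and stop at total time $5R_1$. The result is $v_1+v_2$, with $v_1\in\Ng_0$ and $v_2=1_\Omega(X)v_2$. The remaining factors annihilate $v_1$, by the invariance of $\Ng_0$ and \eqref{gone}.

By (b), each ray which carries $v_2$ has speed at least $1/2$, and it either comes from $\Theta$ or has already left $B_{R_1}$. So $v_2$ is free, and its rays lie outside $B_{R_1}$ after a further time $5R_1$. Thus $v_2$ is annihilated as well. Since the sequences were arbitrary, the norm tends to zero.
\end{proof}

\section{High energy estimate}

We return to the situation of Theorem \ref{main}.

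\begin{theorem}\label{high}
For each $1<p<\infty$ there is a $\Lambda$ such that $W_-\chi_{>2\Lambda}(|D|)$ is bounded in $L^p$.
\end{theorem}

\subsection{The multiple scattering equation}
We glue the resolvents of the tangent models; compare \cite{DV}.

For $x\in\overline\Omega$ let $d(x)$ be the distance from $x$ to the union of the closed faces of $\partial\Theta$ which do not contain $x$. Then $\Omega=M_x$ in $B(x,d(x))$, and
\begin{equation}\label{nest}
|x'-x|<d(x)\ \Longrightarrow\ \text{the axis of }M_{x'}\text{ contains that of }M_x .
\end{equation}

Let $Z=\{x\in\overline\Omega\colon|x|\leq R+4\}$. We attach a function $\ph$ to each $x\in Z$.
\begin{itemize}
\item If $|x|\leq R+3$, we call $x$ \emph{inner} and put $\rho=\min(d(x),1)/100$. We take $\ph$ radial about $x$, equal to $1$ on $B(x,\rho)$ and supported in $B(x,2\rho)$.
\item Otherwise we call $x$ \emph{outer} and take $\rho=1$ and $\ph=\ph_\infty$.
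\end{itemize}
We apply Proposition \ref{fact} to $M_x$ and $\ph$. For inner $x$ we take the caps so small that
\begin{equation}\label{thin}
|y-y'|<d(y')/2\quad\text{for }y\in\supp(b_l\nabla\ph),\quad y'=x+|y-x|e_l .
\end{equation}
Here $M_{y'}=M_l$. The proposition provides a radius $\delta(x)$.

Cover $Z$ by finitely many balls $B(x_j,\delta(x_j))$, and take a subordinate adapted partition of unity $\{\psi_j\}$ near $Z$. Write $M_j,E_j,\ph_j,Q_j$ for the objects attached to $x_j$. Define
\[
\Eg=\sum_j\psi_jG_{M_j}(\lam)[H,\ph_j],\qquad P(g_j)_j=\sum_j\psi_jE_jg_j,\qquad Q=(Q_j)_j .
\]
Then $\Eg=PQ+N$. Here $N$ is negligible from $L^2$ to $L^\infty$, and into every $C^k$ near $\supp\nabla\ph_\infty$. For $\lam\geq1$, $P$ and $Q$ are uniformly bounded in $L^2$, and their $\lam$-derivatives are polynomially bounded.

For inner $j$ we have $\ph_ju=G_{M_j}[H,\ph_j]u$, because $\ph_ju$ has compact support. For outer $j$ we have \eqref{far}. So $u_0=(\sum\psi_j)u$ satisfies
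\begin{equation}\label{eq}
u_0(\cdot,\xi)=\sum_{j\ \rm outer}\psi_je^{ix\xi}+\Eg(|\xi|)u_0(\cdot,\xi).
\end{equation}
The matrix announced in the introduction is $A(\lam)=QP$. It acts on $\bigoplus_jL^2(Y_j)$.

\begin{lemma}\label{Agood}
The family $\chi_{>1}A$ is good.
\end{lemma}

\begin{proof}
The $T_l$ are good, so we have to consider $\lam^{-1}E_{M_l}^*b_l[H,\ph_j]\psi_kE_k$. For outer $j$ this vanishes unless $M_l=M_k=\R^n$.

Let $j$ be inner and suppose that the supports of $b_l\nabla\ph_j$ and $\psi_k$ meet. By \eqref{thin}, $|y'-x_k|<\max(d(y'),d(x_k))$ for some $y'$. By \eqref{nest}, one of the axes of $M_l$ and $M_k$ contains the other. No vertex of $\Theta$ lies in $\supp\nabla\ph_j$. Hence, for every $j$, the two models have a common vertex $x_0\notin\supp\nabla\ph_j$.

The adjoint of our operator is a sum of terms $\lam^{-1}E_k^*\,a\,\mathcal L\,E_{M_l}$. Here $a$ is adapted and vanishes near $x_0$. The operator $\mathcal L$ is $1$, or $(x-x_0)\cdot\nabla$, or $\partial_e$ with $e$ parallel to the axis of $M_l$. For inner $j$ this holds because $\ph_j$ is radial about $x_j$, and both $x_j$ and $x_0$ lie on that axis. Now apply Proposition \ref{shell}, the identity $\partial_eE_{M_l}=i\lam E_{M_l}(e\cdot\w)$ and \eqref{Wa}.
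\end{proof}

\begin{lemma}\label{small}
There is an $L$ such that $\Eg^L$ and $A^{L+1}$ tend to $0$ in $\Bb(L^2)$ as $\lam\to\infty$.
\end{lemma}

\begin{proof}
Since $A^{L+1}=Q(PQ)^LP$, it suffices to treat $\Eg^L$. This is a sum of products of the uniformly bounded factors $\Eg_j=\psi_jG_{M_j}[H,\ph_j]$. Put $h=1/\lam$.

If $M_j=\R^n$, the kernel of $\Eg_j$ is $e^{i\lam|x-y|}$ times a symbol supported away from the diagonal. So $\Eg_j$ moves the semiclassical wave front set forward along straight lines. An outer factor has its output in the forward invariant set $\{|x|\geq R+2,\ x\cdot\xi>0\}$. Outer factors, and factors with $M_j\neq\R^n$, take their input from $|x|\leq R+1$. Hence a product containing two outer factors tends to zero. It remains to show that a product of sufficiently many inner factors tends to zero.

Let $j$ be inner, and consider the kernel of $H_{M_j}^{-1/2}\sin(tH_{M_j}^{1/2})$ for $r\leq\rho/16$ and $\rho\leq r'\leq2\rho$. It vanishes for $t<\rho/2$. For $t\geq4\rho$ its mode $\nu$ is, by \cite{CT},
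\[
c\,(rr')^{\frac{1-n}2}\cos(\pi\nu)\,\mathsf Q_{\nu-1/2}\Big(\frac{t^2-r^2-r'^2}{2rr'}\Big),
\]
where $\mathsf Q$ is the Legendre function of the second kind. This is $O(2^{-\nu}t^{-2})$, together with its derivatives in $t$ and $r'$.

Take $w_j\in C_0^\infty(\rho/4,5\rho)$ equal to $1$ on $[\rho/2,4\rho]$. Integration by parts in $t$ and finite propagation speed give
\[
\Eg_j=\psi_j\int w_j(t)e^{i\lam t}\frac{\sin(tH^{1/2})}{H^{1/2}}\,dt\,[H,\ph_j]+o(1),
\]
where $H$ is now the Laplacian on $\Omega$.

Put $\Sigma=h(H-\lam^2)/2$ and
\[
U[w]=\int w(t)e^{-it\Sigma}dt=\int w(t)e^{it/2h}U(t)\,dt .
\]
Since $\Sigma=(H^{1/2}-\lam)+h(H^{1/2}-\lam)^2/2$, we obtain
\[
\Eg_j=i\psi_jU[w_j]\,[\Sigma,\ph_j]+o(1).
\]
The operators $U[w_j][\Sigma,\ph_j]$ and $\Sigma\psi_jU[w_j]$ are uniformly bounded.

Take $w\in C_0^\infty(0,1)$ with integral $1$ and put $w^\eta(t)=\eta^{-1}w(t/\eta)$. Then $(1-U[w^\eta])\psi_jU[w_j]=O(\eta)$. So we may insert $U[w^\eta]$ between consecutive factors at the cost of $O(\eta)$. Then every $\Sigma$, except those in the first factor applied, can be absorbed by $\Sigma U[w]=-iU[w']$. In the first factor we keep the bounded operator $U[w_j][\Sigma,\ph_j]$. We may place $f(h^2H)$ on its left at the cost of $o(1)$, where $f=1$ near $1$.

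What stands to the left of this bounded operator is a finite sum of integrals of products as in Proposition \ref{escape}, with $R_1=R+5$. Their total time exceeds $22R_1$ if there are enough factors. By dominated convergence these integrals tend to zero. Finally, let $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{high}}
By Lemma \ref{small}, $(1-\Eg)^{-1}$ is uniformly bounded for large $\lam$. By \eqref{eq}, all $\xi$-derivatives of $u_0(\cdot,\xi)$ are then polynomially bounded in $L^2$. Hence
\[
\mathfrak n(\cdot,\xi)=N(|\xi|)u_0(\cdot,\xi)
\]
is $O(|\xi|^{-\infty})$ with all $\xi$-derivatives. This holds in $L^\infty$, and in every $C^k$ near $\supp\nabla\ph_\infty$.

The norms of $W(\chi_{>\Lambda}A)$ in each $L^q$ are bounded uniformly in $\Lambda\geq2$, by Lemma \ref{Agood} and Mikhlin's theorem. The $L^2$ norm of its $(L+1)$-th power tends to $0$ as $\Lambda\to\infty$. By interpolation we can fix a large $\Lambda$ such that the Neumann series for $(1-W(\chi_{>\Lambda}A))^{-1}$ converges in both $\Bb(L^2)$ and $\Bb(L^p)$.

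Let $\hat f\in C_0^\infty$ be supported in $|\xi|\geq\Lambda$. For a function $v(x,\xi)$ write
\[
v^f(\lam)=(2\pi)^{-n/2}\lam^{n-1}\int_{\Sp^{n-1}}v(\cdot,\lam\w)\hat f(\lam\w)\,d\w .
\]
Let $g^0_j=\tilde f$ for outer $j$ and $g_j^0=0$ for inner $j$. Put $g=g^0+Qu_0^f$. Then \eqref{eq} becomes
\begin{equation}\label{sys}
u_0^f=Pg+\mathfrak n^f,\qquad(1-A)g=g^0+Q\mathfrak n^f .
\end{equation}

Expand $Q_j\mathfrak n(\xi)=\sum q_\nu(\xi)\phi_\nu$ in eigenfunctions on $Y_j$. Then
\[
\int E_jQ_j\mathfrak n^f\,d\lam=c\sum_\nu W(\phi_\nu\otimes1)\,|D|^{\frac{n-1}2}q_\nu(D)\chi_{>\Lambda}(|D|)f .
\]
The rank one operators $\phi_\nu\otimes1$ are regular, with bounds polynomial in $\nu$. The $q_\nu$ decrease rapidly in $\xi$, with all derivatives and uniformly in $\nu$. They vanish for $\nu\geq C|\xi|$, because of the factor $\kappa$ in $T_l$. By Lemma \ref{RG}, the $L^p$ norm of the sum is at most $C\|f\|_p$.

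The second equation in \eqref{sys} now shows that $f_j=\int E_jg_j\,d\lam$ satisfies $\|f_j\|_{L^p(M_j)}\leq C\|f\|_p$. By \eqref{sta} and the first equation,
\[
W_-f=\sum_j\psi_jf_j+(2\pi)^{-n/2}\int\mathfrak n(\cdot,\xi)\hat f(\xi)\,d\xi\quad\text{on }Z .
\]
The last term is bounded pointwise by $C\|f\|_p$. Finally, \eqref{far} gives
\[
\ph_\infty W_-f=f+(2\pi)^{-n/2}\int G_0(|\xi|)[H,\ph_\infty]\Big(\sum_j\psi_je^{ix\xi}\hat f_j(\xi)+\mathfrak n(\cdot,\xi)\hat f(\xi)\Big)d\xi .
\]
Only indices with $M_j=\R^n$ occur here. By Lemma \ref{K}, the $L^p$ norm of the right side is at most $C\|f\|_p$. \qed

\section{Low energy estimate}

\begin{theorem}\label{low}
For every $\Lambda>0$, $W_-\chi_{\leq\Lambda}(|D|)$ is good.
\end{theorem}

\begin{proof}
We use the classical reduction to $\Omega'=\Omega\cap B_{R+2}$ by the outgoing Dirichlet-to-Neumann map of the sphere $|x|=R+2$. As an operator from $H^{1/2}$ to $H^{-1/2}$, this map is holomorphic in a neighborhood of $(0,\infty)$ which contains a sector $\{0<|\lam|<\ep,\ |\arg\lam|<\pi/4\}$. Since $n\geq3$, it converges in norm to the corresponding map for Laplace's equation as $\lam\to0$.

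The resulting sesquilinear form on $\{v\in H^1(\Omega')\colon v|_{\partial\Theta}=0\}$ is coercive at $\lam=0$, by Poincar\'e's inequality. For $\lam>0$ it is Fredholm of index zero, and it is injective by Rellich's uniqueness theorem. Hence $u(\cdot,\lam\w)$ and its $\w$-derivatives are holomorphic and bounded in $H^1(\Omega')$, for $\lam$ in a thin sector about $(0,\Lambda]$.

By the local boundedness of solutions of the Dirichlet problem, the same holds in $L^\infty(\Omega\cap B_{R+1})$. By interior regularity it holds in every $C^k$ near $\supp\nabla\ph_\infty$. In these norms Cauchy's estimates give
\[
\|\partial_\xi^\beta u(\cdot,\xi)\|\leq C_\beta|\xi|^{-|\beta|},\qquad0<|\xi|\leq\Lambda .
\]
So the kernel of $(1-\ph_\infty)W_-\chi_{\leq\Lambda}(|D|)$ has bounded support in $x$ and is $O(\la y\ra^{-n})$. This operator is good by H\"older's inequality. The operator $\ph_\infty W_-\chi_{\leq\Lambda}(|D|)$ is good by \eqref{far} and Lemma \ref{K}.
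\end{proof}

Theorems \ref{high} and \ref{low} show that $W_-$ is good. Hence so are its complex conjugate $W_+$ and the inverses $W_\pm^*$. This proves Theorem \ref{main}.

\section{Curved boundaries. Negative result}

\begin{proof}[Proof of Proposition \ref{neg}]
Let $z_0$ be the given point, $\mathbf n$ the outer normal of $\Theta$ and $\kappa_1,\dots,\kappa_{n-1}$ the principal curvatures at $z_0$. Put $\xi_0=-\mathbf n(z_0)$ and $x_0=z_0+\xi_0$. For $c\in\R$ let
\[
\phi(x)=\xi_0\cdot x+\tfrac c2|x-x_0|^2,\qquad f_h=a\,e^{i\phi/h},
\]
where $0\neq a\in C_0^\infty$ is supported close to $x_0$. With $U$ as in section 4, Cook's method gives $W_-f_h=U(T)e^{iThH_0/2}f_h+o(1)$ in $L^2$, for a fixed large $T$.

The ray $x+t\nabla\phi(x)$ hits $\Theta$ transversally at a point $z(x)$ near $z_0$. By convexity it is reflected only once. At time $0$ the reflected ray is at
\[
\Psi(x)=x-2\big((x-z)\cdot\mathbf n(z)\big)\mathbf n(z),\qquad z=z(x).
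\]
At $x_0$, $dz$ is $1-c$ times the projection onto the tangent plane. Hence
\[
J(c):=|\det\Psi'(x_0)|=\prod_i|1+2\kappa_i(1-c)| .
\]

Suppose $J(c)\neq0$. Geometrical optics (\cite{MF}) gives $W_-f_h=a_1e^{i\phi_1/h}+o(1)$ in $L^2$, where $\phi_1$ is real and $|a_1\circ\Psi|^2|\det\Psi'|=|a|^2$. By Fatou's lemma, $\liminf\|W_-f_h\|_p\geq\|a_1\|_p$. Shrinking the support of $a$, we obtain
\[
\|W_-\|_{\Bb(L^p)}\geq J(c)^{\frac1p-\frac12}.
\]
Since some $\kappa_i$ is not zero, $J$ takes arbitrarily large and arbitrarily small positive values. So $W_-$ and its conjugate $W_+$ are unbounded for $p\neq2$.
\end{proof}

\end{document}
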